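\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pf}{\noindent{\it Proof}\quad}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{A Polynomial Bound for Three-Dimensional Corners\\
in Quasirandom Groups via Three Doublings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the three-dimensional Szemer\'edi theorem over quasirandom groups
with a polynomial count. If $G$ is $D$-quasirandom and $A\subseteq G^3$ has
density $\delta\geq C(\log D)^{-c}$, then almost every $g\in G$ is the side
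of at least $(\delta/4)^{12}|G|^3$ corners in $A$. In cyclic groups no
polynomial bound holds, even for the most popular nonzero side.
\end{abstract}

\section{Introduction}

This article grew out of Jin's account \cite{jin} of Szemer\'edi's
combinatorial argument.

\begin{theorem}[Szemer\'edi, 1975 \cite{sz}]
A set of integers of positive upper density contains arbitrarily long
arithmetic progressions.
\end{theorem}

\begin{theorem}[Furstenberg and Katznelson, 1978 \cite{fk}]
A subset of $\Z^k$ of positive upper density contains a homothetic copy of
every finite subset of $\Z^k$.
\end{theorem}

The second theorem reduces to the case of corners, and corners make sense
over any group \cite{bmz}. Let $G$ be a finite group, $x\in G^k$, and
$g\in G$. The {\it corner} with base $x$ and side $g$ consists of the points
\[x^{(m)}:=(gx_1,\ldots,gx_m,x_{m+1},\ldots,x_k),\qquad m=0,1,\ldots,k.\]
For $A\subseteq G^k$ let $c_A(g)$ be the proportion of $x\in G^k$ for which
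this corner lies in $A$. Suppose that $A$ has density $\delta$. Two basic
questions are how small $\delta$ can be before corners with $g\neq e$
disappear, and how small $c_A$ can be in terms of $\delta$.

The hypergraph removal lemma \cite{gowers1,nrs} bounds the average of $c_A$
below by a function of $k$ and $\delta$, but the bound is extremely weak.
Quasipolynomial density bounds have recently been obtained for progressions
\cite{oai} and for two-dimensional corners \cite{jllos}. In dimension three,
\cite{jllos} gives a bound for colourings only. As for the count, Behrend's
construction \cite{behrend} rules out a polynomial bound on the average of
$c_A$ in $\Z/N\Z$ for every $k\geq2$. Chu and Zorin-Kranich \cite{czk} raised
the question of a power bound for three commuting actions. Over the integers
the answer is negative \cite{ds}, and for $k=3$ one can have
$c_A(g)\leq\delta^{c\log(1/\delta)}$ for all $g\neq0$ \cite{triforce}.

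Following Gowers \cite{gowers2}, call $G$ {\it $D$-quasirandom} if each of its
nontrivial irreducible complex representations has dimension at least $D$.
Bergelson and Tao \cite{bt} began the study of multiple recurrence in these
groups. For $k=2$, the work of Bergelson, Robertson and Zorin-Kranich
\cite{brz} and of Austin \cite{austin} shows that
$c_A(g)\geq\delta^4-o(1)$ for most $g$ as $D\to\infty$. These are the closest
earlier results. They concern a pattern governed by graphs. We treat the
first pattern governed by hypergraphs.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $G$ be a
$D$-quasirandom finite group and let $A\subseteq G^3$ have density
$\delta>0$, where $\log D\geq(2/\delta)^C$. Then
\[c_A(g)\geq(\delta/4)^{12}\]
for all but at most $D^{-1/20}|G|$ elements $g\in G$.
\end{theorem}

The group $\mathrm{SL}_2(\mathbb F_q)$ is $(q-1)/2$-quasirandom for $q\geq4$,
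so we obtain the following.

\begin{corollary}
There is a $c>0$ such that, for $G=\mathrm{SL}_2(\mathbb F_q)$, every subset
of $G^3$ containing no corner with side $g\neq e$ has density
$O((\log|G|)^{-c})$.
\end{corollary}

To our knowledge, neither a polynomial count nor a density bound of this
strength was known for three-dimensional corners over any infinite family of
groups. The exponent $12$ cannot be lowered below $6$
(Proposition \ref{lower}). We have not been able to treat dimensions four and
higher.

We use no result of \cite{jin}, but we keep two features of the proof given
there. One is a mixing lemma that needs only weak regularity. The other is
the use of a bounded number of widely separated scales. Our scales are finite
and polynomially related, which is why a single logarithm appears. The removal
lemma is replaced by three applications of the Cauchy--Schwarz inequality,
which we call doublings.

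Several tools come from elsewhere. The encoding of corners by simplices is
Solymosi's \cite{solymosi}. Weak regularity is due to Frieze and Kannan
\cite{frieze}, and the use of entropy to prove regularity to Tao \cite{tao}.
The sampling step in Lemma \ref{mixing} is the pinning argument of Montanari
\cite{montanari} and of Raghavendra and Tan \cite{rt}. A doubling is a
conditionally independent copy, as used by Zhang and Yeung \cite{zy}.

In \S\ref{prelim} we fix notation and restate the problem in terms of four
sets, each of which ignores one coordinate. In \S\ref{facts} we prove that
$c_A$ is nearly constant and record two regularity lemmas. The mixing lemma is
in \S\ref{mixsec}, and the doublings and the proof of Theorem \ref{main} are
in \S\ref{proofsec}. In \S\ref{question} we bound the exponent from below in
every dimension and ask about $k\geq4$.

\section{Notation and Tools}\label{prelim}

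$\blacklozenge$: In \S\ref{prelim}--\S\ref{proofsec}, $G$ is a finite
$D$-quasirandom group. Averages over $G$ and $L^2$ norms use the uniform
probability measure. Logarithms are natural.

\bigskip

\noindent{\bf \S\ref{prelim}.1 Quasirandomness}\quad
For real functions on $G$ let $f*h(x):=\E_yf(y)h(y^{-1}x)$ and
$\check f(x):=f(x^{-1})$. We use quasirandomness only through the following
inequality \cite{gowers2,bnp}:
\begin{equation}\label{bnp}
\|f*h-(\E f)(\E h)\|_2\leq D^{-1/2}\|f\|_2\|h\|_2.
\end{equation}
For functions bounded by $1$ in absolute value, it implies
\begin{align}
\bigl|\E_{v,v'}\,u(v)w(v')\bigl(f(v^{-1}v')-\E f\bigr)\bigr|&\leq D^{-1/2},
\label{edge}\\
\Bigl|\E_{a_0a_1a_2a_3=e}\prod_{i=0}^3f_i(a_i)-\prod_{i=0}^3\E f_i\Bigr|
&\leq D^{-1/2}.\label{four}
\end{align}
Indeed, the average in (\ref{edge}) is $\E_x(\check u*w)(x)(f(x)-\E f)$, and
the first average in (\ref{four}) is $\E_x(f_0*f_1)(x)\,(f_2*f_3)(x^{-1})$.

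\bigskip

\noindent{\bf \S\ref{prelim}.2 Labels}\quad
A {\it label} is a function with values in a finite set. Its {\it size} is
the logarithm of the cardinality of that set, so sizes add when labels are
joined into a tuple. For finite-valued random variables we write
$X\approx_\eta X'$ if $\sum_x|\PP(X=x)-\PP(X'=x)|\leq\eta$. This relation is
preserved when the same random map is applied to both sides.

\begin{definition}
To {\em resample $Y$ from $V$} is to draw $\tilde Y$ from the conditional law
of $Y$ given $V$, using fresh randomness. We say that $Y$ is
{\em $\eta$-independent of $S$ given $V$} if
$(Y,V,S)\approx_\eta(\tilde Y,V,S)$.
\end{definition}

Write $\mathrm H$ for Shannon entropy and $\mathrm I$ for mutual information.
We need three facts about this notion.
\begin{enumerate}
\item[(I1)] It holds if $\mathrm I(Y;S\mid V)\leq\eta^2/2$. This is Pinsker's
inequality.
\item[(I2)] If it holds for $S$, then it holds for anything computed from
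$(V,S)$ and independent randomness.
\item[(I3)] If $\omega$ is independent of $(Y,V)$, and it holds conditionally
on each value of $\omega$, then it holds. This is the triangle inequality,
since the law of $Y$ given $V$ is unaffected by the conditioning.
\end{enumerate}

\noindent{\bf \S\ref{prelim}.3 Corners as simplices}\quad
Given $a=(a_0,\ldots,a_k)\in G^{k+1}$, put $g=a_0\cdots a_k$ and
$x_i=(a_i\cdots a_k)^{-1}$. The map $a\mapsto(x,g)$ is a bijection. The $i$-th
coordinate of $x^{(m)}$ is $a_0\cdots a_{i-1}$ for $i\leq m$ and
$(a_i\cdots a_k)^{-1}$ for $i>m$. Hence the set
$E_m:=\{a\mid x^{(m)}\in A\}$ does not depend on the coordinate $a_m$, and
\begin{equation}\label{encode}
c_A(g)=\PP\Bigl(\,\bigcap_mE_m\Bigm|a_0\cdots a_k=g\Bigr),\qquad
c_A(e)=\delta.
\end{equation}

$\blacklozenge$: For $k=3$, indices are read modulo $4$. We write $\PP$ for
the uniform measure on $G^4$ and $\PP_\Sigma$ for the uniform measure on
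$\Sigma:=\{a\mid a_0a_1a_2a_3=e\}$. A {\it pair} is a two-element subset $P$
of $\{0,1,2,3\}$, and $a_P:=(a_i)_{i\in P}$. The pairs $\{i,i+1\}$ are the
{\it sides}, and $\{0,2\}$, $\{1,3\}$ are the {\it diagonals}.

\medskip

The measure $\PP_\Sigma$ is invariant under cyclic shifts of the indices, and
any three coordinates are independent and uniform under it.

\section{Concentration and Weak Regularity}\label{facts}

The first lemma holds in every dimension. It reduces Theorem \ref{main} to a
lower bound for the average of $c_A$.

\begin{lemma}\label{conc}
Let $E_0,\ldots,E_k\subseteq G^{k+1}$, where $E_m$ does not depend on $a_m$.
Put $c(g):=\PP(\bigcap_mE_m\mid a_0\cdots a_k=g)$ and $\Lambda:=\E_gc(g)$.
Then
\[\E_g|c(g)-\Lambda|\leq2(k/D)^{1/2^{k+1}}.\]
\end{lemma}

\pf Let $\psi$ be the indicator function of $\{g\mid c(g)>\Lambda\}$ minus its
mean. Then $|\psi|\leq1$ and
\[\E_g|c(g)-\Lambda|=2\,\E_a\,\psi(a_0\cdots a_k)\prod_m1_{E_m}(a).\]
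For $n\geq1$ define
\[N_n:=\E\prod_{\epsilon\in\{0,1\}^n}
\psi(b_1^{\epsilon_1}\cdots b_n^{\epsilon_n}),\]
where the $2n$ elements $b_i^0,b_i^1$ are independent and uniform. Applying
the Cauchy--Schwarz inequality once in each coordinate removes the sets $E_m$
and gives $\E_g|c(g)-\Lambda|\leq2N_{k+1}^{1/2^{k+1}}$.

Clearly $N_1=0$. For $n\geq2$ fix the $b_i^0,b_i^1$ with $i\leq n-2$ and put
\[h(y):=\prod_{\epsilon\in\{0,1\}^{n-2}}
\psi(b_1^{\epsilon_1}\cdots b_{n-2}^{\epsilon_{n-2}}y).\]
By (\ref{bnp}), the average over the four remaining elements is
\[\E\,h(bd)h(bd')h(b'd)h(b'd')=\|h*\check h\|_2^2
\leq(\E h)^4+1/D\leq(\E h)^2+1/D.\]
The average of $(\E h)^2$ over the fixed elements is $N_{n-1}$. Thus
$N_n\leq N_{n-1}+1/D$, and so $N_{k+1}\leq k/D$. \qed

\begin{lemma}\label{fk}
Let $E_0,\ldots,E_3\subseteq G^4$, where $E_m$ does not depend on $a_m$, and
let $\eta>0$. There are six labels $Y_P(a_P)$, each of size at most
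$4\eta^{-2}$, such that the functions
$f_m:=\PP(E_m\mid(Y_P)_{P\not\ni m})$ satisfy
\[\Bigl|\PP\Bigl(\bigcap_mE_m\Bigr)-\E f_0f_1f_2f_3\Bigr|\leq4\eta.\]
\end{lemma}

\pf Start with constant labels. Suppose that for some $m$ there are functions
$u_P$ with $|u_P|\leq1$ and
\begin{equation}\label{cut}
\Bigl|\E\,(1_{E_m}-f_m)\prod_{P\not\ni m}u_P(a_P)\Bigr|>\eta.
\end{equation}
By multilinearity we may take each $u_P$ to have values $\pm1$. Join $u_P$ to
$Y_P$. This raises $\|f_m\|_2^2$ by more than $\eta^2$ and does not lower the
other three norms. So the process stops within $4\eta^{-2}$ steps.

Now replace $1_{E_m}$ by $f_m$, one index at a time. When $a_m$ is fixed, each
of the other three factors is a function of two coordinates. Since (\ref{cut})
never holds, each replacement costs at most $\eta$. \qed

\begin{lemma}\label{pair}
Let $x,y$ be independent and uniform in $G$, let $Y(x,y)$ be a label of size
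at most $R$, and let $R',\eta>0$. There are labels $V'(x)$ and $V''(y)$, each
of size at most $2RR'/\eta^2$, with the following property. For all labels
$\alpha,\beta$ of size at most $R'$, the label $Y$ is $\eta$-independent of
$(\alpha(x),\beta(y))$ given $V:=(V'(x),V''(y))$.
\end{lemma}

\pf Start with constant $V'$ and $V''$. If the conclusion fails for
$\alpha,\beta$, join $\alpha$ to $V'$ and $\beta$ to $V''$. By (I1) this
lowers $\mathrm H(Y\mid V)$ by more than $\eta^2/2$. Since
$\mathrm H(Y)\leq R$, there are at most $2R/\eta^2$ steps. \qed

\section{Mixing Lemma}\label{mixsec}

Under $\PP_\Sigma$ the six labels $Y_P$ can be far from independent. For
example, $a_0a_1$ determines $a_2a_3$. The next lemma says which independence
survives. In it, $S_l$ always denotes an arbitrary label of $(a_l,a_{l+1})$ of
size at most $R$.

\begin{lemma}[Mixing Lemma]\label{mixing}
There is an absolute constant $C_0$ with the following property. Let $R\geq1$,
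$0<\eta\leq1$, and $\log D\geq(2R/\eta)^{C_0}$. Let $P=\{i,j\}$ be a pair and
let $Y(a_P)$ be a label of size at most $R$. Then there are labels $V_i(a_i)$
and $V_j(a_j)$, each of size at most $(2R/\eta)^{C_0}$, such that the
following hold with $V:=(V_i,V_j)$.
\begin{enumerate}
\item[(i)] For all labels $\alpha,\beta$ of size at most $R$, the label $Y$ is
$\eta$-independent of $(\alpha(a_i),\beta(a_j))$ given $V$.
\item[(ii)] If $P=\{i,i+1\}$, then under $\PP_\Sigma$ the label $Y$ is
$\eta$-independent of $(S_{i-1},S_{i+1})$ given $V$.
\item[(iii)] If $P$ is a diagonal, then under $\PP_\Sigma$ the label $Y$ is
$11\eta$-independent of $S:=(S_0,S_1,S_2,S_3)$ given $V$.
\end{enumerate}
\end{lemma}

\pf Let $T:=(3R/\eta^2)^{15}$ and take $V$ from Lemma \ref{pair} with $R'=TR$.
This gives the size bound and Part (i).

\medskip

Part (ii): Put $\omega:=a_{i+1}a_{i+2}$. Under $\PP_\Sigma$ the elements
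$a_i,a_{i+1},\omega$ are independent and uniform, and
\[a_{i-1}=\omega^{-1}a_i^{-1},\qquad a_{i+2}=a_{i+1}^{-1}\omega.\]
For fixed $\omega$, therefore, $S_{i-1}$ is a label of $a_i$ and $S_{i+1}$ is
a label of $a_{i+1}$. Apply Part (i) and (I3).

\medskip

Part (iii): By cyclic symmetry we may assume $P=\{0,2\}$. If $v_0,\ldots,v_3$
are independent and uniform, then $a_l:=v_l^{-1}v_{l+1}$ has law $\PP_\Sigma$.
In these coordinates the label $U_m:=S_{m+1}$ does not depend on $v_m$.

Put $F:=(Y,V)$. Take independent uniform elements $v_l^t$ for $t\geq0$, with
$v_l^0=v_l$. For $q\in\Z_{\geq0}^m$ and a function $X$ of $(v_0,\ldots,v_3)$,
let $X[q]$ be the value of $X$ when $v_l$ is replaced by $v_l^{q_l}$ for all
$l<m$. For a set $Q$ of such indices put $X[Q]:=(X[q])_{q\in Q}$.

\medskip

{\bf Claim 1}\quad For each $m\in\{0,\ldots,4\}$ there is a box
$Q_m=\prod_{l<m}\{0,\ldots,t_l\}$ with $|Q_m|\leq(3R/\eta^2)^{2^m-1}$, and a
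random variable $S^*$ computed from
\[F[Q_m\setminus\{0\}],\qquad (U_l[Q_m])_{l\geq m},\]
and independent randomness, such that $(F,S^*)\approx_{m\eta}(F,S)$.

\medskip

\noindent{\it Proof of Claim 1}\quad For $m=0$ take $S^*=S$. Assume the claim
for some $m<4$. Let
\[U:=U_m[Q_m],\qquad W^0:=\bigl(F[Q_m],(U_l[Q_m])_{l>m}\bigr),\]
and let $W^t$ be obtained from $W^0$ by replacing $v_m$ with $v_m^t$. Since
$U$ does not involve $v_m$, the joint law of $U,W^0,W^1,\ldots$ is invariant
under permutations of the $W^t$. With $n:=\lceil2R|Q_m|/\eta^2\rceil$, the
chain rule gives
\[\sum_{t=0}^{n-1}\mathrm I(U;W^0\mid W^1,\ldots,W^t)
=\mathrm I(U;W^1,\ldots,W^n)\leq\mathrm H(U)\leq R|Q_m|.\]
So some term, say the one with $t=t_m<n$, is at most $\eta^2/2$. Let $\tilde U$
be $U$ resampled from $(W^1,\ldots,W^{t_m})$. By (I1) we have
$(W^0,U)\approx_\eta(W^0,\tilde U)$.

Compute the new $S^*$ by the old rule, with $\tilde U$ in place of $U$. This
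changes the law of $(F,S^*)$ by at most $\eta$. The new $S^*$ uses only the
data allowed for $Q_{m+1}:=Q_m\times\{0,\ldots,t_m\}$. Finally,
$|Q_{m+1}|\leq n|Q_m|\leq(3R/\eta^2)|Q_m|^2$.
\hfill$\blacksquare$ (Claim 1)

\medskip

Let $Q:=Q_4$, so that $|Q|\leq T$. The corresponding $S^*$ is computed from
$F[Q\setminus\{0\}]$ and independent randomness alone. Regarding $F$ as a
function of $(a_0,a_2)$, we have
\[F[q]=F(x_{q_0q_1},y_{q_2q_3}),\qquad
x_{rs}:=(v_0^r)^{-1}v_1^s,\quad y_{rs}:=(v_2^r)^{-1}v_3^s.\]

\medskip

{\bf Claim 2}\quad Replacing all the $x_{rs}$ and $y_{rs}$ by independent
uniform elements changes the law of $F[Q]$ by at most $\eta$.

\medskip

\noindent{\it Proof of Claim 2}\quad Fix a possible value of the array $F[Q]$.
When the $y$'s are fixed, the indicator of this value has the form
$\prod_{r,s}f_{rs}(x_{rs})$ with $f_{rs}$ taking values in $\{0,1\}$. Replace
the $x_{rs}$ one at a time. When $x_{rs}$ is replaced, fix all variables except
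$v_0^r$ and $v_1^s$. The other factors then form a product $u(v_0^r)w(v_1^s)$,
so by (\ref{edge}) the step costs at most $D^{-1/2}$. Then treat the $y$'s in
the same way.

The probability of each value thus changes by at most $2TD^{-1/2}$. There are
at most $\exp(T(R+4TR^2/\eta^2))$ values. The claim follows if $C_0$ is large
enough. \hfill$\blacksquare$ (Claim 2)

\medskip

Work now with independent $x$'s and $y$'s, and condition on all of them except
$x_{00}$ and $y_{00}$. The array $F[Q\setminus\{0\}]$ is then determined by $V$
together with
\[\alpha(x_{00}):=(Y(x_{00},y_{rs}))_{(r,s)\neq(0,0)},\qquad
\beta(y_{00}):=(Y(x_{rs},y_{00}))_{(r,s)\neq(0,0)}.\]
These labels have size at most $TR=R'$. By the choice of $V$, (I2), and (I3),
the label $Y$ is $\eta$-independent of $S^*$ given $V$ in this model.

Write a prime for laws in the independent model, and let $\tilde Y$ be $Y$
resampled from $V$. The resampling rule is the same in both models. Hence
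\begin{align*}
(Y,V,S)&\approx_{4\eta}(Y,V,S^*)\approx_\eta(Y,V,S^*)'
\approx_\eta(\tilde Y,V,S^*)'\\
&\approx_\eta(\tilde Y,V,S^*)\approx_{4\eta}(\tilde Y,V,S),
\end{align*}
which proves Part (iii). \qed

\section{Proof of the Main Theorem}\label{proofsec}

Theorem \ref{main} will follow quickly from the next lemma, which compares
$\PP$ with $\PP_\Sigma$ on sets defined by labels of pairs.

\begin{lemma}\label{key}
There is an absolute constant $C_1$ with the following property. Let $H\geq1$,
$0<\eta\leq1$, and $\log D\geq(2H/\eta)^{C_1}$. For each pair $P$ let
$Y_P(a_P)$ be a label of size at most $H$. For each $m$ let $B_m$ be an event
determined by the three labels $Y_P$ with $m\notin P$, and put
$B:=\bigcap_mB_m$. Then
\[\PP(B)\geq\PP_\Sigma(B)^8-161\eta.\]
\end{lemma}

\pf List the pairs as
\[P_1=\{0,2\},\ P_2=\{1,3\},\quad P_3=\{0,1\},\ P_4=\{2,3\},\quad
P_5=\{1,2\},\ P_6=\{3,0\}.\]
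For odd $s$ the pair $P_{s+1}$ is the complement of $P_s$. Write $Y_s$ for
$Y_{P_s}$. Define scales by
\[R_1:=2H,\qquad R_{s+1}:=R_s+2(2R_s/\eta)^{C_0}.\]
If $C_1$ is large enough, then $\log D\geq R_7$ and
$e^{4R_7}D^{-1/2}\leq\eta$.

For $s=1,\ldots,6$ let $V^s$ be given by Lemma \ref{mixing} for the label $Y_s$
and the scale $R=R_s$. Let $\tilde Y_s$ be $Y_s$ resampled from $V^s$, with
independent randomness for different $s$. The resampling rules are the same
under $\PP$ and $\PP_\Sigma$, because $a_{P_s}$ is uniform under both. Put
\[Z_s:=(\tilde Y_1,\ldots,\tilde Y_s,Y_{s+1},\ldots,Y_6),\qquad
b_s:=\PP_\Sigma(Z_s\in B),\]
where $B$ is viewed as a set of six-tuples of label values. Thus
$b_0=\PP_\Sigma(B)$.

Let $X_s$ be the tuple obtained from $Z_{s-1}$ by deleting $Y_s$ and, when $s$
is odd, also $Y_{s+1}$.

\medskip

{\bf Claim 1}\quad Under $\PP_\Sigma$ the label $Y_s$ is $11\eta$-independent
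of $X_s$ given $V^s$.

\medskip

\noindent{\it Proof of Claim 1}\quad Let $S_l$ consist of $Y_{\{l,l+1\}}$
together with all components of $V^1,\ldots,V^{s-1}$ that are labels of $a_l$
or of $a_{l+1}$. Its size is at most $R_s$.

If $s\leq2$, the entries of $X_s$ that have not been resampled are the labels
of the four sides. The resampled entry, if there is one, is computed from
$V^1$. So $X_s$ is computed from $(S_0,\ldots,S_3)$ and independent
randomness. Apply Lemma \ref{mixing} (iii) and (I2).

If $s\geq3$, write $P_s=\{i,i+1\}$. The entries of $X_s$ that have not been
resampled, if there are any, are the labels of the sides $\{i-1,i\}$ and
$\{i+1,i+2\}$. These two sides cover all four indices, so $(S_{i-1},S_{i+1})$
also determines $V^1,\ldots,V^{s-1}$. Apply Lemma \ref{mixing} (ii) and (I2).
\hfill$\blacksquare$ (Claim 1)

\medskip

For even $s$, the tuple $X_s$ consists of all entries of $Z_{s-1}$ other than
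$Y_s$. So Claim 1 gives
\begin{equation}\label{even}
b_s\geq b_{s-1}-11\eta\qquad(s=2,4,6).
\end{equation}

\medskip

{\bf Claim 2} (Doubling)\quad For odd $s$ we have
$b_s\geq b_{s-1}^2-11\eta$.

\medskip

\noindent{\it Proof of Claim 2}\quad Write $B=B'\cap B''$, where
\[B':=\bigcap_{m\in P_{s+1}}B_m,\qquad B'':=\bigcap_{m\in P_s}B_m.\]
Membership in $B'$ does not involve entry $s+1$, and membership in $B''$ does
not involve entry $s$. Work under $\PP_\Sigma$, put $\mathcal G:=(V^s,X_s)$,
and define
\[p':=\PP_\Sigma(Z_{s-1}\in B'\mid\mathcal G),\quad
\tilde p:=\PP_\Sigma(Z_s\in B'\mid\mathcal G),\quad
p'':=\PP_\Sigma(Z_{s-1}\in B''\mid\mathcal G).\]
The first two are conditional probabilities of the same condition on
$(Y_s,X_s)$ and on $(\tilde Y_s,X_s)$. Hence Claim 1 gives
$\E|p'-\tilde p|\leq11\eta$.

Given $\mathcal G$, the variable $\tilde Y_s$ is independent of $Y_{s+1}$.
Therefore $b_s=\E\,\tilde p\,p''$. Both $p'$ and $p''$ are at least
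$p:=\PP_\Sigma(Z_{s-1}\in B\mid\mathcal G)$, so
\[b_s\geq\E\,p'p''-11\eta\geq\E\,p^2-11\eta\geq b_{s-1}^2-11\eta.\]
\hfill$\blacksquare$ (Claim 2)

\medskip

By Claim 2 and (\ref{even}) we have $b_{s+2}\geq b_s^2-22\eta$ for $s=0,2,4$.
Since squaring is $2$-Lipschitz on $[0,1]$, it follows that
\begin{equation}\label{eight}
b_6\geq b_0^8-154\eta.
\end{equation}

It remains to pass from $\PP_\Sigma$ to $\PP$. The tuple $Z_6$ is computed from
$V^1,\ldots,V^6$ and independent randomness. Grouping components by
coordinate, we may regard $V^1,\ldots,V^6$ as four labels, one of each $a_i$,
each of size at most $R_7$. By (\ref{four}), their joint laws under $\PP$ and
$\PP_\Sigma$ differ by at most $e^{4R_7}D^{-1/2}\leq\eta$. Thus
$\PP(Z_6\in B)\geq b_6-\eta$.

Finally, $Z_s\approx_\eta Z_{s-1}$ under $\PP$ for every $s$. To see this, let
$P_s=\{i,j\}$. Fix the two coordinates outside $P_s$, and the randomness used
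for $\tilde Y_1,\ldots,\tilde Y_{s-1}$. Of the five entries of $Z_{s-1}$ other
than $Y_s$, one is then constant, two are labels of $a_i$, and two are labels
of $a_j$. Each has size at most $H$. As $R_s\geq2H$, Lemma \ref{mixing} (i)
and (I3) apply. Consequently
\[\PP(B)=\PP(Z_0\in B)\geq\PP(Z_6\in B)-6\eta\geq b_6-7\eta,\]
and (\ref{eight}) completes the proof. \qed

\noindent{\bf The ideas behind Lemma \ref{key}}:\quad
Under $\PP$, the six labels of pairs are nearly independent once suitable
labels of single coordinates are known. Under $\PP_\Sigma$ this fails, because
the labels of complementary sides may be related. But no event $B_m$ involves
two complementary pairs. So we may read their labels from two conditionally
independent copies of the configuration. This breaks the relation and at
worst squares the probability of $B$. The six pairs form three complementary
couples, which accounts for the exponent $2^3$. Quasirandomness ensures that no
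further relations remain. It is used for the diagonals, in Lemma \ref{mixing}
(iii), and for the single coordinates, through (\ref{four}). Each $V^s$ has to
withstand only the $V^r$ with $r<s$. The scales therefore grow polynomially,
and only six times.

\begin{theorem}\label{removal}
There is an absolute constant $C$ with the following property. Let
$E_0,\ldots,E_3\subseteq G^4$, where $E_m$ does not depend on $a_m$. If
$\PP_\Sigma(\bigcap_mE_m)\geq\delta>0$ and $\log D\geq(2/\delta)^C$, then
\[\PP\Bigl(\bigcap_mE_m\Bigr)\geq11(\delta/4)^{12}.\]
\end{theorem}

\pf Put $\eta:=(\delta/4)^{12}$. Take $Y_P$ and $f_m$ from Lemma \ref{fk}, and
let $B_m:=\{f_m\geq\delta/8\}$ and $B:=\bigcap_mB_m$. The set
$E_m\setminus B_m$ depends on only three coordinates, so
\[\PP_\Sigma(E_m\setminus B_m)=\PP(E_m\setminus B_m)
=\E\,f_m1_{\{f_m<\delta/8\}}\leq\delta/8.\]
Hence $\PP_\Sigma(B)\geq\delta/2$. For large $C$, Lemma \ref{key} applies with
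$H=4\eta^{-2}$. Since $(\delta/8)^4(\delta/2)^8=16\eta$ and
$161(\delta/8)^4<1$, we obtain
\[\PP\Bigl(\bigcap_mE_m\Bigr)\geq(\delta/8)^4\,\PP(B)-4\eta
\geq(\delta/8)^4\bigl((\delta/2)^8-161\eta\bigr)-4\eta\geq11\eta.\]
\qed

\noindent{\it Proof of Theorem \ref{main}}\quad
Let $E_m$ be as in \S\ref{prelim}.3, and again put $\eta:=(\delta/4)^{12}$. By
(\ref{encode}) and Theorem \ref{removal}, the average of $c_A$ is at least
$11\eta$. By Lemma \ref{conc} and Markov's inequality, the proportion of $g$
with $c_A(g)<\eta$ is at most $2(3/D)^{1/16}/(10\eta)$. This is at most
$D^{-1/20}$ once $C$ is large enough. \qed

\begin{remark}
If $\bigcap_mE_m\subseteq\Sigma$, then Theorem \ref{removal} forces
$\PP_\Sigma(\bigcap_mE_m)=O((\log D)^{-1/C})$. So it takes
$\Omega((\log D)^{1/C})$ such sets to cover $\Sigma$. In the
number-on-forehead model of \cite{cfl}, four players therefore need
$\Omega(\log\log|G|)$ bits to decide whether $a_0a_1a_2a_3=e$ in
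$G=\mathrm{SL}_2(\mathbb F_q)$, even nondeterministically. With public coins
an equality test decides this in $O(1)$ bits.
\end{remark}

\section{A Question}\label{question}

A random set has $c_A\approx\delta^{k+1}$. The following example shows that the
exponent must be larger, in every family of groups. For $k=2$ it is essentially
the construction of \cite{triforce}.

\begin{proposition}\label{lower}
Let $k\geq2$, $1\leq\gamma<2k$, and $\epsilon>0$. There is a $\delta_0>0$ such
that, for every nontrivial finite group $G$, some $A\subseteq G^k$ has density
$\delta\geq\delta_0$ and satisfies
$\E_{g\neq e}\,c_A(g)\leq\epsilon\delta^\gamma$.
\end{proposition}

\pf Let $N$ be a large prime. By \cite{behrend} there is a set
$W\subseteq\Z/N\Z$ of size $N^{1-o(1)}$ with no nontrivial three-term
progression. Choose independent uniformly random functions
$\phi_1,\ldots,\phi_k$ and $\psi_1,\ldots,\psi_{k-1}$ from $G$ to $\Z/N\Z$. For
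$x\in G^k$ put $z_i:=\phi_i(x_i)$ and $w_t:=\psi_t(x_t^{-1}x_{t+1})$. Let $A$
consist of those $x$ for which
\[\sum_iz_i+\sum_tw_t=0\quad\mbox{and}\quad z_t+2w_t\in W\ \mbox{ for all }t<k.\]
Each $x$ lies in $A$ with probability
$\rho:=N^{-1}(|W|/N)^{k-1}=N^{-1-o(1)}$.

Fix $x$ and $g\neq e$. Put $d_i:=\phi_i(gx_i)-z_i$ and
$d'_t:=\psi_t(x_t^{-1}g^{-1}x_{t+1})-w_t$. These $2k-1$ quantities are uniform,
and independent of each other and of the $z_i$ and $w_t$. Suppose that the
corner with base $x$ and side $g$ lies in $A$. The linear condition gives
$d'_t=-(d_1+\cdots+d_t)$ for $t<k$, and $d_1+\cdots+d_k=0$.

If $t<k$ and $d_1=\cdots=d_{t-1}=0$, then the quantity $z_t+2w_t$ takes values
of the form $\ell-d_t$, $\ell$, $\ell+d_t$ at the points $x^{(t)}$, $x^{(0)}$,
$x^{(k)}$. All three lie in $W$, so $d_t=0$. By induction, all the $d_i$ and
$d'_t$ vanish. Hence the corner lies in $A$ with probability at most
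$\rho N^{1-2k}$.

By linearity of expectation, some choice of the functions gives
\[\delta-\tfrac12N^{2k-1}\,\E_{g\neq e}\,c_A(g)\geq\rho/2.\]
Then $\delta\geq\delta_0:=\rho/2$ and
$\E_{g\neq e}\,c_A(g)\leq2N^{1-2k}\delta$. Since $\gamma-1<2k-1$, this is at
most $\epsilon\delta^\gamma$ for large $N$. \qed

So the best exponent over quasirandom groups is $4$ for $k=2$ and lies between
$6$ and $12$ for $k=3$. Lemma \ref{conc} and the doubling argument do not
depend on the dimension. What is missing for $k\geq4$ is the mixing lemma. In
the proof of Lemma \ref{mixing} (iii), each label to be removed ignores a
single $v_m$, and so do all its copies. For larger $k$ one must also remove
labels that are invariant under translating a block of consecutive $v_m$.
Translations of overlapping blocks do not commute, so the copies lose their
invariance.

\begin{question}
Is there, for every $k\geq4$, a constant $C_k$ with the following property?
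For each $\delta\in(0,1/2]$ and all sufficiently quasirandom $G$, every
$A\subseteq G^k$ of density $\delta$ has $c_A(g)\geq\delta^{C_k}$ for most
$g\in G$.
\end{question}

\end{document}
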